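\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm, enumerate, fullpage}
\usepackage{tikz-cd}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\begin{center}
{\Large \textbf{Complex geodesics and complete\\[.3em] para-quaternionic K\"ahler manifolds}}\\[1em]
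Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that every real-analytic para-quaternionic K\"ahler metric, in any dimension $4n$, is locally isometric to a geodesically complete one. The complete manifolds are spaces of complex geodesics of strongly convex domains in $\C^{n+1}$. We show that every such space is para-quaternionic K\"ahler and determines the domain. The construction rests on a complex Monge--Amp\`ere equation satisfied by the dual of the Kobayashi metric. As an application, we obtain local completions of the deformed temporal $c$-map metrics and of the real-analytic Euclidean ones.
\end{abstract}

\section*{Introduction}

The para-HK/QK correspondence of Dyckmanns and Vaughan \cite{DV} produces para-quaternionic K\"ahler metrics in every dimension $4n$. Among them are one-parameter deformations of the temporal and Euclidean supergravity $c$-map metrics of \cite{CDMV}. Like the twistor constructions of \cite{DJS}, it does not tell us whether the resulting metrics are pieces of complete manifolds.

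In the Riemannian theory completeness is a central and restrictive condition. A complete simply connected quaternionic K\"ahler manifold is analytic, and so is determined by any of its germs. For positive scalar curvature it is symmetric, by the recent proofs of the LeBrun--Salamon conjecture \cite{OAI,HLW}. For negative scalar curvature complete non-symmetric families are known \cite{LB2,CDS}, but other $c$-map metrics run into curvature singularities \cite{CST}. In split signature the symmetric spaces have been classified \cite{AC}, and we know of no complete non-homogeneous example of dimension at least eight in the literature.

The main goal of this paper is to show that in split signature completeness puts no restriction at all on an analytic germ. We use the following conventions.

\begin{definition}
A \emph{para-hyper-K\"ahler} structure $(G,I,J)$ consists of a pseudo-Riemannian metric and anticommuting skew-symmetric endomorphism fields with $I^2=-1$ and $J^2=1$, such that the fundamental two-forms of $I$, $J$ and $IJ$ are closed.
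\end{definition}

Such a structure is parallel and Ricci-flat, and is also called hypersymplectic \cite{DJS}.

\begin{definition}
A \emph{para-quaternionic K\"ahler} manifold $(M,g,Q)$ of dimension $4n$ has a parallel bundle $Q$, locally spanned by skew-symmetric $I,J,IJ$ obeying the above algebra, and curvature tensor
\begin{equation}\label{eq:R}
R=\nu R_0+W\;,\qquad \nu=\frac{scal}{4n(n+2)}\neq0\;.
\end{equation}
Here $R_0$ is the normalised curvature tensor of para-quaternionic projective space, and $W$ is trace-free and commutes with $Q$. An \emph{isomorphism} is an isometry preserving $Q$.
\end{definition}

For $n>1$ the decomposition \eqref{eq:R} is automatic. Multiplying $g$ by a non-zero constant, possibly negative, we can always arrange that $\nu=4$.

Our complete manifolds come from several complex variables. Let $D\subset\C^{n+1}$ be a bounded strongly convex domain with smooth boundary, and let $K$ be its Kobayashi metric. By Lempert's theorem \cite{Le}, through each point of $D$ in each complex direction there passes exactly one complex geodesic, that is, a holomorphic disc which is isometrically embedded for the Kobayashi distance. Let $M(D)$ be the space of unparametrised complex geodesics, and let $K^*$ be the norm on $T^*D$ dual to $K$. The spaces involved fit into the diagram
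\[
\begin{tikzcd}[column sep=14mm, row sep=5mm]
 & (T^*D\setminus0)_{4n+4} \arrow{dl} \arrow{dr} & \\
D_{2n+2} \arrow[mapsto]{rr} & & M(D)_{4n}
\end{tikzcd}
\]
in which the subscripts are real dimensions. We will prove the following for all $n\ge1$.
\begin{enumerate}[(i)]
\item The function $K^*$ is a K\"ahler potential for a para-hyper-K\"ahler structure on $T^*D\setminus0$. In particular, its complex Hessian has constant determinant (Theorem \ref{thm:cone}).
\item The space $M(D)$ is a simply connected para-quaternionic K\"ahler manifold. Its isomorphisms are exactly those induced by holomorphic and antiholomorphic equivalences of domains (Theorem \ref{thm:M}).
\item If no null geodesic of $M(D)$ stays in a compact set, then $M(D)$ is geodesically complete. This is the case for all domains close to the ball (Theorem \ref{thm:complete}).
\item Every real-analytic para-quaternionic K\"ahler germ is, up to scale, a germ of some geodesically complete $M(D)$ (Theorem \ref{thm:germ}).
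\end{enumerate}
Statements (i) and (ii) need no smallness or analyticity assumption. To our knowledge the equation in (i) is also new as a property of the Kobayashi metric. The completions in (iv) are smooth and are not claimed to be analytic.

The idea of obtaining split-signature geometry from holomorphic discs is due to LeBrun and Mason \cite{LM}, who treated self-dual conformal four-manifolds; see also \cite{Ma}. Recovering a metric from a quadratic family of degenerate two-forms goes back to \cite{HKLR}, and passing between a cone and its base to Swann \cite{Sw,DJS}. The local twistor theory behind Section \ref{sec:germ} is that of \cite{LB1,DJS}. Symplectic aspects of Lempert's theory appear in \cite{Se,Do}, and complex geodesics near the boundary have been studied by rescaling in, for instance, \cite{KN}. What is needed beyond these ideas is control of \emph{all} geodesics of an indefinite metric. For $n>1$ most null geodesics do not lie in the totally null submanifolds that twistor theory parametrises. The control must also be uniform under perturbations which change the curvature by a large amount, since the germ in (iv) is arbitrary.

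\section{The para-quaternionic K\"ahler manifold of a convex domain}\label{sec:M}

Put $N=n+1$ and write $D=\{r<0\}\subset\C^N$, where $r$ is smooth and has positive definite real Hessian near $\bar D$. We use coordinates $(z,w)$ on $T^*\C^N$, and write $w\cdot v=\sum w_jv_j$ and $\partial r=(\partial r/\partial z_j)$. The unit disc is denoted by $\Delta$.

A \emph{stationary pair} $(\vp,\psi)$ consists of holomorphic maps $\vp:\Delta\to D$ and $\psi:\Delta\to\C^N$, of class $C^{1/2}$ on $\bar\Delta$, such that
\begin{equation}\label{eq:stat}
r\circ\vp=0\;,\qquad \psi(\zeta)=\zeta\,p(\zeta)\,\partial r(\vp(\zeta))\qquad\text{for }|\zeta|=1\;,
\end{equation}
with a function $p>0$. The notion is invariant under holomorphic changes of coordinates, with $\psi$ transforming as a covector. Let $\cC=\cC(D)$ be the set of stationary pairs. We need the following results of Lempert \cite{Le}; see also \cite[Sec.\ 2]{BPT} and \cite[Sec.\ 1]{HW}.
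\begin{enumerate}[(L1)]
\item Stationary pairs are smooth on $\bar\Delta$, and $\rho:=\psi\cdot\vp'$ is a positive constant. The maps $\vp$ that occur are exactly the complex geodesics. They satisfy $K(\vp(0),\vp'(0))=1$ and determine $\psi$ up to a positive factor.
\item The map $(\vp,\psi)\mapsto(\vp(0),\rho\vp'(0))$ is a bijection $\cC\to TD\setminus0$. Its inverse is smooth with values in $C^k(\bar\Delta)$ for every $k$, and $K$ is smooth on $TD\setminus 0$.
\end{enumerate}
Thus $\cC$ is a manifold of dimension $4N$. A tangent vector is a variation $(\dot\vp,\dot\psi)$. For $\zeta\in\bar\Delta$ define the evaluation map and the one-form
\[
e_\zeta(\vp,\psi):=(\vp(\zeta),\psi(\zeta))\;,\qquad \Theta_\zeta:=e_\zeta^*(w\cdot dz)\;.
\]

\begin{lemma}\label{lem:ev}
The map $e_0:\cC\to T^*D\setminus0$ is a diffeomorphism, and $\rho=K^*\circ e_0$.
\end{lemma}

\begin{proof}
Let $\chi:\bar\Delta\to\bar D$ be continuous, holomorphic in $\Delta$, with $\chi(0)=\vp(0)$. By convexity and \eqref{eq:stat}, the holomorphic function $\zeta^{-1}\psi\cdot(\vp-\chi)$ has non-negative real part on the circle. Taking the mean gives
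\[
\re\,\psi(0)\cdot\chi'(0)\le\rho\;,
\]
and by strict convexity equality holds only for $\chi=\vp$. Hence $K^*(\vp(0),\psi(0))=\rho$, and $e_0$ is injective.

Given $(z,w)$ with $w\ne0$, let $v$ maximise $\re\,w\cdot v$ on the smooth hypersurface $\{K(z,\cdot)=1\}$. Take a pair with $\vp(0)=z$ and $\vp'(0)=v$. Then $\re\psi(0)$ also attains its maximum at $v$, so $w$ is a positive multiple of $\psi(0)$. Therefore $e_0$ is surjective.

Differentiating \eqref{eq:stat} shows that $\re(\zeta^{-1}\dot\psi\cdot\dot\vp)=\frac12\,p\Hess r(\dot\vp,\dot\vp)$ on the circle. If $\dot\vp(0)=\dot\psi(0)=0$, the left side has mean zero, so $\dot\vp=0$. Then $\dot\psi=(\dot p/p)\psi$ on the circle. The real function $\dot p/p=\dot\psi\cdot\vp'/\rho$ extends holomorphically and vanishes at $0$, so it is zero. Thus $de_0$ is injective.
\end{proof}

From now on we identify $\cC$ with $T^*D\setminus0$. Let $I$ be its complex structure, $\Theta=w\cdot dz$, $\Omega=d\Theta$, and let $\xi$ be the real vector field generating the dilations of $w$.

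\begin{theorem}\label{thm:cone}
There is a para-hyper-K\"ahler structure $(G,I,J)$ on $T^*D\setminus0$ whose fundamental two-forms are $i\partial\bar\partial K^*$, $-\re\Omega$ and $-\im\Omega$. It satisfies $\nabla\xi=\frac12 Id$ and $G(\xi,\xi)=\frac12K^*$. In the coordinates $(\eta_a)=(z,w)$,
\begin{equation}\label{eq:MA}
\det\left(\frac{\partial^2K^*}{\partial\eta_a\partial\bar\eta_b}\right)=\left(-\frac14\right)^{N}\;.
\end{equation}
\end{theorem}

\begin{proof}
On a fixed tangent vector, $\Theta_\zeta=\psi\cdot\dot\vp$ is holomorphic in $\zeta$. On the circle $\zeta^{-1}\Theta_\zeta=p\,\partial r\cdot\dot\vp$ is imaginary, because $r\circ\vp$ stays zero. Comparing Fourier coefficients gives
\[
\Theta_\zeta=\Theta+\zeta\alpha-\zeta^2\bar\Theta
\]
with an imaginary one-form $\alpha$. Since $d\rho=\vp'\cdot d\psi+\psi\cdot d\vp'$, we have
\begin{equation}\label{eq:alpha}
\alpha-d\rho=\psi'(0)\cdot dz-\vp'(0)\cdot dw\;.
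\end{equation}
The right side has type $(1,0)$, so $\alpha=\bar\partial\rho-\partial\rho$. With $\sigma:=2\partial\bar\partial\rho$ we obtain
\begin{equation}\label{eq:pencil}
\Omega_\zeta:=\sum_{j}d\psi_j(\zeta)\wedge d\vp_j(\zeta)=\Omega+\zeta\sigma-\zeta^2\bar\Omega\;.
\end{equation}

Define a real endomorphism $J$ anticommuting with $I$ by $\Omega(JX,Y)=\sigma(X,Y)$ for $X\in T^{0,1}$ and $Y\in T^{1,0}$. Split $X\in T\cC\otimes\C$ into types as $X'+X''$. Using $\bar\sigma=-\sigma$, we find
\[
\iota_X\Omega_\zeta=\Omega(X'+\zeta JX'',\cdot)-\zeta\,\bar\Omega(JX'+\zeta X'',\cdot)\;.
\]
For $\zeta\neq0$ the kernel of $\Omega_\zeta$ is therefore $\{X''-\zeta JX'':J^2X''=X''\}$. By the first expression in \eqref{eq:pencil} this kernel has dimension at least $2N$. Hence $J^2=1$.

For real $X,Y$ the definition of $J$ gives $\sigma(X,Y)=2i\im\Omega(JX,Y)$. The symmetric tensor
\[
G(X,Y):=i\partial\bar\partial\rho\,(X,IY)=-\re\Omega(JX,Y)
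\]
is thus non-degenerate, and
\[
G(I\cdot,\cdot)=i\partial\bar\partial\rho\;,\qquad G(J\cdot,\cdot)=-\re\Omega\;,\qquad G(IJ\cdot,\cdot)=-\im\Omega\;.
\]
These forms are closed, so $(G,I,J)$ is para-hyper-K\"ahler. The matrix of $J:T^{0,1}\to T^{1,0}$ has determinant of modulus one, and $G$ has complex signature $(N,N)$. This gives \eqref{eq:MA}.

Finally, $\rho(z,\lambda w)=|\lambda|\rho(z,w)$ implies
\begin{equation}\label{eq:Jxi}
\iota_\xi\Omega=\Theta\;,\qquad\iota_{J\xi}\Omega=-\partial\rho\;.
\end{equation}
So $G(\xi,\cdot)=\frac12d\rho$, and $\nabla\xi$ is symmetric. Together with $\mathcal L_\xi G=G$ this yields $\nabla\xi=\frac12Id$.
\end{proof}

The group $\R^{>0}\times\mathrm{Aut}(\Delta)$ acts on $\cC$ by
\begin{equation}\label{eq:action}
(\vp,\psi)\longmapsto\left(\vp\circ a,\ t\,\frac{\psi\circ a}{a'}\right)\;.
\end{equation}
The action is free and proper because the maps $\vp$ are isometric embeddings. Its orbit space is $M(D)$, which is thus a manifold of dimension $4n$. The level set $S:=\{\rho=1\}$ is a principal $\mathrm{Aut}(\Delta)$-bundle over $M(D)$.

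The vector field $V_b$ generated by $b(\zeta)\partial_\zeta\in\mathfrak{su}(1,1)$ is $(\dot\vp,\dot\psi)=(b\vp',b\psi'-b'\psi)$. By \eqref{eq:alpha},
\[
\iota_{V_b}\Omega=-2b(0)\,\partial\rho-b'(0)\,\Theta\;.
\]
Comparison with \eqref{eq:Jxi} shows that the orbits of \eqref{eq:action} are tangent to the span of $\xi,I\xi,J\xi,IJ\xi$. Let $\cH$ be the orthogonal complement of this span. It is the common kernel of $d\rho$ and all $\Theta_\zeta$. Since $\Theta_\zeta(V_b)=\rho\,b(\zeta)$, the $\mathfrak{su}(1,1)$-valued form $\Theta_\zeta\,\partial_\zeta$ on $S$ is the principal connection with horizontal distribution $\cH$.

An element $a\in\mathrm{Aut}(\Delta)$ transforms $\Theta_\zeta$ into $\Theta_{a(\zeta)}/a'(\zeta)$. It therefore rotates the three fundamental forms by the adjoint representation and preserves $G$. Consequently $G/(2\rho)$ and the span of $I,J,IJ$ descend from $\cH$ to a metric $g$ and a bundle $Q$ on $M(D)$.

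\begin{theorem}\label{thm:M}
The triple $(M(D),g,Q)$ is a simply connected para-quaternionic K\"ahler manifold with $\nu=4$. The isomorphisms $M(D)\to M(D')$ are in natural bijection with the holomorphic and antiholomorphic diffeomorphisms $D\to D'$.
\end{theorem}

\begin{proof}
The first part is Swann's argument. Let $\nabla^\cH$ be the projection of $\nabla$ to $\cH$. It commutes with $I$ and $J$, and in horizontal directions it lifts the Levi-Civita connection of $g$. So $Q$ is parallel. The frames $(I,J,IJ)$ of $Q$ form a bundle with two components, exchanged by $(I,J)\mapsto(-I,J)$. The bundle $S$ is one of them, and $\cH$ is the Levi-Civita connection on it.

Since $\nabla\xi=\frac12Id$, the curvature of $G$ annihilates $\xi,I\xi,J\xi,IJ\xi$. Its restriction $W$ to $\cH$ is therefore trace-free and commutes with $Q$. By the formulae of Gauss and O'Neill, the curvature of $g$ differs from $W$ by a universal expression in $g,I,J$. For the flat cone this expression is the curvature $4R_0$ of para-quaternionic projective space \cite[Sec.\ 3.3]{DJS}. This proves \eqref{eq:R}, also for $n=1$.

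The quotient of $S$ by rotations of $\Delta$ is $P(T^*D)\cong D\times\C P^n$. It is a disc bundle over $M(D)$, so $M(D)$ is simply connected.

Biholomorphisms preserve the whole construction. Complex conjugation $(z,w)\mapsto(\bar z,\bar w)$ preserves $G$ and $J$ and reverses $I$. It thus induces an isomorphism from $M(D)$ to the manifold of the conjugate domain, which exchanges the two components of the frame bundle.

Conversely, take an isomorphism $M(D)\to M(D')$. After conjugating $D'$ if necessary, it lifts to an isomorphism $S\to S'$ of bundles with connection. This extends to an equivariant diffeomorphism $\cC(D)\to\cC(D')$ preserving every $\Theta_\zeta$. The latter preserves $\Omega$, so it is holomorphic, and it descends to a biholomorphism $P(T^*D)\to P(T^*D')$. Since the domains are bounded, the compact fibres $\C P^n$ are mapped to fibres. We obtain a biholomorphism $D\to D'$. The map of cones covers it and preserves $\Theta$, so it is its cotangent lift.
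\end{proof}

We will work with geodesics of $M(D)$ through their horizontal lifts $x(t)$ to $S$, which we call \emph{horizontal geodesics}. They satisfy
\begin{equation}\label{eq:geo}
\nabla_{\dot x}\dot x=-G(\dot x,\dot x)\,\xi\;.
\end{equation}

\section{Geodesic completeness}\label{sec:complete}

We say that $r$ has \emph{size} $A$ if $\operatorname{diam}D\le A$, if $|dr|\ge1/A$ on $\partial D$, and if $\|r\|_{C^4}\le A$ and $\Hess r\ge1/A$ on the $1/A$-neighbourhood of $\bar D$. Every strongly convex domain has a defining function of some size. Let $r_B=|z|^2-1$ define the ball $B$. A non-constant maximal geodesic is \emph{trapped} if it is contained in a compact set.

\begin{theorem}\label{thm:complete}
\begin{enumerate}[(a)]
\item If $M(D)$ has no trapped null geodesic, then it is geodesically complete.
\item For every $A$ there is $\eta>0$ with the following property. If $r$ has size $A$ and $\|r-r_B\|_{C^{3,1/2}(\{|z|<2\})}\le\eta$, then $M(D)$ has no trapped null geodesic.
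\end{enumerate}
\end{theorem}

The strategy is as follows. A geodesic that ends in finite time must become asymptotically null, and we show that it then escapes to infinity at an exponential rate. Along such a path $M(D)$ approaches the model $M(B)$ so quickly that a conservation law of the model survives as a bound. That bound forbids escape in finite time.

\subsection{Boundary values}

For a disc $m=[\vp]\in M(D)$ define its \emph{depth}
\[
\delta(m):=\max_{\bar\Delta}\,(-r\circ\vp)>0\;.
\]
The set $\{\delta\ge c\}$ is compact for $c>0$, being the image of the part of $P(T^*D)$ over $\{r\le-c\}$. Let $\Lev$ be the Levi form of $r$. For $X=(\dot\vp,\dot\psi)\in\cH$ over a point of $S$, and $|\zeta|=1$, put
\[
h_\zeta(X):=p(\zeta)\Lev(\dot\vp(\zeta))\;,\qquad
\|X\|^2:=\frac1\delta\max_{|\zeta|=1}\Lev(\dot\vp(\zeta))\;.
\]
The vector $\dot\vp(\zeta)$ is complex tangent to $\partial D$, because $\Theta_\zeta(X)=0$. Hence $h_\zeta$ depends neither on the coordinates nor on the defining function. The expression $\|\cdot\|$ descends to a continuous norm on $TM(D)$. It is independent of the coordinates and is unchanged when $r$ is multiplied by a constant. Lengths of curves will always refer to this norm. Under a reparametrisation $a\in\mathrm{Aut}(\Delta)$,
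\begin{equation}\label{eq:repar}
p(\zeta)\longmapsto\frac{p(a(\zeta))}{|a'(\zeta)|}\;,\qquad h_\zeta\longmapsto\frac{h_{a(\zeta)}}{|a'(\zeta)|}\;.
\end{equation}

\begin{lemma}\label{lem:rad}
For $|\zeta|=1$ the radical of the semi-definite form $h_\zeta$ is a $\nabla^\cH$-parallel subbundle of $\cH$, on which $dp(\zeta)$ vanishes.
\end{lemma}

\begin{proof}
By the proof of Theorem \ref{thm:cone}, the kernel of $\Omega_\zeta$ is the $(-1)$-eigenbundle $\cN_\zeta$ of the parallel endomorphism $(\re\zeta+\im\zeta\,I)J$. It has real rank $2N$. By \eqref{eq:stat}, $e_\zeta$ maps into a manifold of real dimension $2N$. Since $\ker de_\zeta\subset\cN_\zeta$, it follows that $\ker de_\zeta=\cN_\zeta$.

Suppose that $X\in\cH$ has $\dot\vp(\zeta)=0$. Then $de_\zeta(X)=c\,de_\zeta(\xi)$ for some real $c$, so $X-c\xi\in\cN_\zeta$. The bundle $\cN_\zeta$ splits into horizontal and vertical parts and does not contain $\xi$, so $c=0$. The radical is therefore $\cH\cap\cN_\zeta$. The last claim holds because $p(\zeta)$ is a function of $e_\zeta$.
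\end{proof}

\subsection{The models}

Our two models are the ball and its projective image $\Sigma=\{r_\Sigma<0\}$, where $z=(z_0,z')\in\C\times\C^n$ and $r_\Sigma=\re z_0+|z'|^2$. We let $\cC(\Sigma)$ consist of those pairs, transported from the ball, for which $\vp$ is bounded.

In homogeneous coordinates $Z\in\C^{N,1}$ both defining functions have the form $\la Z,Z\ra/|\la Z,o\ra|^2$. Here $o\ne0$ is fixed, with $\la o,o\ra=-1$ for $B$ and $\la o,o\ra=0$ for $\Sigma$. Complex geodesics are planes $\Pi\subset\C^{N,1}$ of signature $(1,1)$, so that
\[
M(B)=U(N,1)/(U(1,1)\times U(n))\;.
\]
Write $o=o_\Pi+o_\perp$ according to $\Pi\oplus\Pi^\perp$. A disc is bounded exactly when $o_\Pi$ is timelike, and then
\begin{equation}\label{eq:depth}
1/\delta=-\la o_\Pi,o_\Pi\ra=|o_\perp|^2-\la o,o\ra\;.
\end{equation}

\begin{lemma}\label{lem:model}
In both models $h_\zeta$ is parallel in horizontal directions. Every non-constant null geodesic through a bounded disc has a half on which all discs are bounded and $\delta\to0$.
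\end{lemma}

\begin{proof}
The metric $g$ is invariant on the symmetric space $M(B)$. On a tangent vector $v\in\mathrm{Hom}(\Pi,\Pi^\perp)$ it is therefore a constant multiple of $\operatorname{tr}(vv^*)$. The geodesics are $\exp(tX)\Pi$, where $X$ acts as $v$ on $\Pi$ and as $-v^*$ on $\Pi^\perp$.

Let $x\in S$ lie over $\Pi$. The group $U(n)$ fixes $x$, so the vertical part of $X$ at $x$ is a $U(n)$-invariant linear function of $v$, and must vanish. Thus $\exp(tX)x$ is a horizontal geodesic, along which $\exp(tX)$ induces parallel transport. Since $h_\zeta$ is invariant, it is parallel.

Now let $v\neq0$ be null. The $\Pi^\perp$-component $u(t)$ of $\exp(-tX)o$ satisfies
\[
u''=-vv^*u\;,\qquad u'(0)=-v\,o_\Pi\;.
\]
The Hermitian operator $-vv^*$ on $\Pi^\perp$ has trace zero. We claim that it has a unit eigenvector $e$, with eigenvalue $\lambda\ge0$, such that $\la v\,o_\Pi,e\ra\ne0$. If $vv^*\ne0$, take any eigenvector with $\lambda>0$. Then $v^*e$ is timelike, so it is not orthogonal to the timelike vector $o_\Pi$. If $vv^*=0$, the kernel of $v$ is a null line, so $v\,o_\Pi\ne0$, and we take $e$ in this direction.

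The function $f=\la u,e\ra$ satisfies $f''=\lambda f$ and $f'(0)\neq0$. Hence $|f|^2$ is strictly convex, and it increases to infinity on one of the two half-lines. Along that half-line $1/\delta\ge|f|^2$ by \eqref{eq:depth}.
\end{proof}

\begin{lemma}\label{lem:stab}
Let $r_0$ be $r_B$ or $r_\Sigma$, let $\cK$ be a compact subset of the corresponding cone, and let $U$ be a bounded neighbourhood of the union of its closed discs. Suppose that $r$ is smooth and that $\eta:=\|r-r_0\|_{C^{3,1/2}(U)}$ is sufficiently small. Then for $x$ in a fixed neighbourhood of $\cK$ there is a solution $(\vp,\psi,p)$ of \eqref{eq:stat} for $r$ with $(\vp(0),\psi(0))=x$. It is smooth in $x$. Together with its $x$-derivatives of order at most two, it differs from the model solution by $O(\eta)$, uniformly in $\zeta$.
\end{lemma}

\begin{proof}
Consider the map
\[
(\vp,\psi,p)\longmapsto\big(r\circ\vp,\ \psi-\zeta p\,\partial r\circ\vp,\ \vp(0),\ \psi(0)\big)\;,
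\]
where $\vp,\psi$ are holomorphic, $p$ is real, and all functions on the circle are of class $C^{\beta}$ with $0<\beta<1$. We claim that for $r=r_0$ its linearisation at a stationary pair is invertible. A projective transformation and a scaling reduce this to the pair $\vp=(\zeta,0)$, $\psi=(1,0)$, $p=1$ of the ball. There the first two components of the linearisation are
\[
2\re(\bar\zeta\dot\vp_0)\;,\qquad\dot\psi_0-\dot p-\zeta\overline{\dot\vp_0}\;,\qquad\dot\psi_j-\zeta\overline{\dot\vp_j}\quad(1\le j\le n)\;.
\]
In the last expression the Fourier modes of the two terms overlap only in degrees $0$ and $1$. So it can be prescribed freely together with $\dot\vp_j(0)$ and $\dot\psi_j(0)$, and these data determine $\dot\vp_j$ and $\dot\psi_j$. The first expression and $\dot\vp_0(0)$ determine $\dot\vp_0$ up to an imaginary multiple of $\zeta$. The imaginary part of the second expression and $\dot\psi_0(0)$ fix this multiple and $\dot\psi_0$, and the real part gives $\dot p$. The Hilbert transform is bounded on $C^\beta$, so the claim follows.

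The implicit function theorem with $\beta=\frac12$ gives the solutions, and the $O(\eta)$ bound for them and their first $x$-derivatives. The second $x$-derivatives solve the linearised equation with a right side involving third derivatives of $r$ along $\vp$. This right side differs from that of the model by $O(\eta)$ in $C^{1/4}$. Invertibility for $\beta=\frac14$ gives the remaining bound.
\end{proof}

Suppose that $r$ defines a strongly convex domain $D$, possibly after a polynomial automorphism of $\C^N$. The solutions in Lemma \ref{lem:stab} are non-constant discs with boundary in $\partial D$, so they belong to $\cC(D)$. By \eqref{eq:pencil}, $G$ is computed from their first $x$-derivatives. We conclude that near $\cK$, in the coordinates $(z,w)$,
\begin{equation}\label{eq:close}
\rho,\ G,\ J,\ \cH,\ p(\zeta),\ h_\zeta\quad\text{differ from those of the model by $O(\eta)$ in $C^1$.}
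\end{equation}
The depth differs from that of the model by $O(\eta)$ and is uniformly Lipschitz. By \eqref{eq:geo}, horizontal geodesics converge to those of the model on compact time intervals as $\eta\to0$.

\subsection{Discs of small depth}

Let $r$ have size $A$, and let $m=[\vp]$ have small depth $\delta$. Parametrise it so that $r(\vp(0))=-\delta$, and let $q$ be the boundary point nearest to $\vp(0)$. An affine map followed by a quadratic shear $z_0\mapsto z_0+P(z')$ gives coordinates centred at $q$ in which
\[
r=\re z_0+|z'|^2+O(|z'|^3+|z_0||z'|+|z_0|^2)\;,\qquad\vp(0)=(-\delta+O(\delta^2),0)\;.
\]
Pass to the coordinates $(z_0/\delta,z'/\sqrt\delta)$ and replace $r$ by $r/\delta$. We call the result \emph{adapted coordinates} at $m$. On each bounded set the new defining function differs from $r_\Sigma$ by $O(\sqrt\delta)$ in $C^4$. So \eqref{eq:close} holds with $\eta=O(\sqrt\delta)$ on each compact subset of $\cC(\Sigma)$, with constants depending only on that subset and on $A$.

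In adapted coordinates $\vp(0)=(-1,0)+O(\delta)$. Since $r\circ\vp$ has a minimum at $0$, the direction of $\vp'(0)$ is within $O(\sqrt\delta)$ of the hyperplane $dz_0=0$. Let $\cK_0\subset\cC(\Sigma)$ be the compact set of pairs
\[
\vp=(-1,\zeta e)\;,\qquad\psi=(\zeta/2,\bar e)\;,\qquad|e|=1\;,
\]
all of which have $\rho=p=1$ and depth one. The map $x\mapsto(\vp(0),\rho\vp'(0))$ is a local diffeomorphism in the model, and it changes by $O(\sqrt\delta)$ in $C^1$. Hence one of the discs given by Lemma \ref{lem:stab} has the same centre and direction as $m$, and by (L2) it is $m$. Thus \emph{$m$ has a lift to $S$ within $O(\sqrt\delta)$ of $\cK_0$ in adapted coordinates}.

\begin{lemma}\label{lem:est}
There are constants $C,\tau>0$, depending on $D$, with the following properties. A geodesic with $\|\dot\gamma(0)\|\le1$ exists for $|t|\le\tau$. The function $\log\delta$ is $C$-Lipschitz with respect to length. Along every horizontal geodesic, and for all $|\zeta|=1$,
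\begin{gather}
\left|\frac{d}{dt}h_\zeta(\dot x)\right|\le C\sqrt\delta\,\|\dot x\|\,h_\zeta(\dot x)\;,\label{eq:h}\\
\left|\frac{d}{dt}\log p(\zeta)\right|^2\le\frac{C\,h_\zeta(\dot x)}{\delta\,p(\zeta)}\;,\qquad\qquad\frac1\delta\le C\max_{|\zeta|=1}p(\zeta)\;.\label{eq:p}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:repar}, the inequality \eqref{eq:h} and the first inequality in \eqref{eq:p} do not depend on the choice of lift. Since $|a'|$ has mean one on the circle, the second inequality in \eqref{eq:p} follows for all lifts from $\min p\ge1/(C\delta)$ for one lift.

For small $\delta$ use the lift near $\cK_0$ in adapted coordinates. There the Christoffel symbols are bounded, $\|\cdot\|$ is comparable to the Euclidean norm, and the rescaled function $\delta p$ is close to one. This gives the first two statements and the lower bound for $p$. By Lemma \ref{lem:rad}, both $dp(\zeta)$ and $\nabla^\cH h_\zeta$ descend to the quotient of $\cH$ by the radical of $h_\zeta$, on which $h_\zeta$ is uniformly positive. The first is bounded after rescaling, which gives \eqref{eq:p}. The second is $O(\sqrt\delta)$ in horizontal directions by \eqref{eq:close} and Lemma \ref{lem:model}, which gives \eqref{eq:h}.

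The remaining discs form a compact set, and the same arguments apply to a compact set of lifts.
\end{proof}

\begin{lemma}\label{lem:half}
There are $\delta_0,\epsilon_0,L>0$, depending only on $A$, with the following property. Let $v\in T_mM(D)$ satisfy
\[
\delta(m)\le\delta_0\;,\qquad\|v\|=1\;,\qquad|g(v,v)|\le\epsilon_0\;.
\]
Then the geodesic tangent to $v$ has a segment of length at most $L$, leaving $m$ in one of the two directions, that ends at a disc of depth at most $\delta(m)/2$.
\end{lemma}

\begin{proof}
Otherwise there are domains $D_k$ with defining functions of size $A$, and unit vectors $v_k$ at $m_k$, such that $\delta(m_k)\to0$, $g(v_k,v_k)\to0$, and the conclusion fails with $L=k$. In adapted coordinates a subsequence of the horizontal lifts converges to a non-zero horizontal null vector at a point of $\cK_0$. By Lemma \ref{lem:model}, its horizontal geodesic has a compact segment in $\cC(\Sigma)$ ending at depth less than $1/4$. On this segment the geodesics of $v_k$ converge, together with their lengths and rescaled depths. This is a contradiction for large $k$.
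\end{proof}

\medskip
\noindent{\it Proof of Theorem \ref{thm:complete}(a):}\\[0.1cm]
Suppose that $\gamma:[0,T)\to M(D)$ is an inextendible geodesic with $T<\infty$. By Lemma \ref{lem:est},
\[
\|\dot\gamma(t)\|\ge\frac{\tau}{T-t}\;.
\]
So $\gamma$ has infinite length. Since $g(\dot\gamma,\dot\gamma)$ is constant, the unit tangent $v=\dot\gamma/\|\dot\gamma\|$ satisfies $g(v,v)\to0$. Discard an initial segment so that $|g(v,v)|\le\epsilon_0$ throughout, and let $s\in[0,\infty)$ be the length parameter.

If $\delta$ were bounded below on $\gamma$, the limit set of $v(s)$ would be a non-empty compact set of unit null vectors. It would be invariant under the geodesic flow parametrised by length, and would yield a trapped null geodesic. Hence $\inf\delta=0$.

Choose $s_0$ such that $\delta(s_0)$ is smaller than $\delta_0$ and smaller than the minimum of $\delta$ on $[0,L]$. Any parameter at which the depth is this small exceeds $L$. Lemma \ref{lem:half} can therefore be applied repeatedly. It gives $s_1,s_2,\ldots>L$ with
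\[
|s_{j+1}-s_j|\le L\;,\qquad\delta(s_j)\le2^{-j}\delta(s_0)\;.
\]
In particular $s_j\to\infty$. Given $s>s_0$, take the first $j$ with $s_j\ge s$. Then $s_j-s\le L$ and $j\ge(s-s_0)/L$. Since $\log\delta$ is Lipschitz, we obtain
\begin{equation}\label{eq:decay}
\delta(s)\le C'\,2^{-s/L}\;.
\end{equation}

Lift $\gamma$ to a horizontal geodesic $x(t)$. By \eqref{eq:decay}, the integral $\int_0^T\sqrt\delta\,\|\dot x\|\,dt=\int_0^\infty\sqrt\delta\,ds$ is finite. Then \eqref{eq:h} shows that $h_\zeta(\dot x)$ is bounded, uniformly in $t$ and $\zeta$. Now \eqref{eq:p} gives
\[
\left|\frac d{dt}\sqrt{p(\zeta)}\right|\le\frac{C''}{\sqrt\delta}\le C'''\max_{|\zeta|=1}\sqrt{p(\zeta)}\;.
\]
By Gronwall's inequality $\max p$ is bounded on the finite interval $[0,T)$. By \eqref{eq:p} so is $1/\delta$, contradicting \eqref{eq:decay}. \qed

\medskip
\noindent{\it Proof of Theorem \ref{thm:complete}(b):}\\[0.1cm]
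Suppose that $r_k\to r_B$ in $C^{3,1/2}$, that each $r_k$ has size $A$, and that each $M(D_k)$ has a trapped null geodesic $\gamma_k$. The infimum of $\delta$ on $\gamma_k$ is positive. It is at least $\delta_0$, since otherwise Lemma \ref{lem:half} would produce a smaller value.

Each $\gamma_k$ thus has a horizontal lift starting at a point $(z_k,w_k)$ with $r_k(z_k)\le-\delta_0$ and $\rho=1$. These points lie in a compact subset of $\cC(B)$. After rescaling the parameters and passing to a subsequence, the initial velocities converge to a non-zero horizontal null vector of $\cC(B)$. By Lemma \ref{lem:model}, its geodesic reaches depth less than $\delta_0/2$ in finite time. By \eqref{eq:close} the same is true of $\gamma_k$ for large $k$, a contradiction. \qed

\section{Completions of local metrics and of the $c$-map}\label{sec:germ}

In this section we realise a prescribed germ by changing the sphere in a thin tube around one circle. The curvature of the germ may be arbitrarily far from that of $M(B)$. However, it only affects the \emph{fourth} order of contact with the sphere along the circle, and Theorem \ref{thm:complete} requires smallness only in $C^{3,1/2}$.

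We first recall the spinor description of the cone \cite[Sec.\ 4]{DJS}. Let $(M,g,Q)$ be para-quaternionic K\"ahler with $\nu=4$. Locally $TM=H\otimes E$ and $g=\varepsilon\otimes\varepsilon_E$, where $(H,\varepsilon)$ and $(E,\varepsilon_E)$ are real symplectic bundles with connection, of ranks $2$ and $2n$. Equation \eqref{eq:R} implies
\begin{equation}\label{eq:spin}
\begin{aligned}
R^H(h_1\otimes e_1,h_2\otimes e_2)h&=\kappa\,\varepsilon_E(e_1,e_2)\big(\varepsilon(h_1,h)h_2+\varepsilon(h_2,h)h_1\big)\;,\\
R^E(h\otimes e_1,h\otimes e_2)&=0\;,
\end{aligned}
\end{equation}
with a universal constant $\kappa\neq0$. On the total space of $H^\C$ there is the one-form $\vartheta:=\varepsilon(\pi,\nabla\pi)$. Define
\[
\mathcal U(M):=\{\pi\in H^\C:\ i\varepsilon(\pi,\bar\pi)>0\}/\pm1\;,\qquad\rho:=i\varepsilon(\pi,\bar\pi)\;,
\]
and let $\Theta_\zeta$ be the pull-back of $i\vartheta$ under $\pi\mapsto\pi+\zeta\bar\pi$. The substitutions $\pi\mapsto a\pi+b\bar\pi$ with $|a|>|b|$ define an action of $\R^{>0}\times\mathrm{Aut}(\Delta)$, under which $\Theta_\zeta$ transforms as it does under \eqref{eq:action}.

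The level set $\{\rho=1\}$ is one component of the frame bundle of $Q$, and $\Theta_\zeta\,\partial_\zeta$ is its Levi-Civita connection form. Reversing the signs of $\varepsilon$ and $\varepsilon_E$ gives the other component. For $M=M(D)$ and the appropriate sign we therefore have $\mathcal U(M)=\cC(D)$, with the same forms $\Theta_\zeta$. Under this identification
\begin{equation}\label{eq:equiv}
e_\zeta(\pi)=e_0(\pi+\zeta\bar\pi)\qquad(|\zeta|<1)\;,
\end{equation}
and multiplying $\pi$ by $c\in\C^*$ multiplies $w$ by $c^2$.

\begin{theorem}\label{thm:germ}
Let $(M_1,g_1,Q_1)$ be a real-analytic para-quaternionic K\"ahler manifold of dimension $4n$, scaled so that $\nu=4$, and let $m_1\in M_1$. There is a strongly convex domain $D\subset\C^{n+1}$ such that $M(D)$ is geodesically complete and has an open subset isomorphic to a neighbourhood of $m_1$.
\end{theorem}

\begin{proof}
Let $M_0=M(B)$, and let $m_0$ be the disc $\vp=(\zeta,0)$. Let $\pi_0$ represent the pair with $\psi=(1,0)$. Identify the symplectic fibres $H$ and $E$ at $m_1$ with those at $m_0$. For $i=0,1$ use normal coordinates $u\in H\otimes E$ on $M_i$, and trivialise both bundles by radial parallel transport. All data extend holomorphically to small complex $u$. We obtain holomorphic forms
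\[
\vartheta_i=\varepsilon(\pi,d\pi+\Gamma_i\pi)
\]
in the variables $(u,\pi)$, where $\Gamma_i$ is the connection form of $H$. We work in a conical neighbourhood of $\{0\}\times H_+$, where
\[
H_+:=\{a\pi_0+b\bar\pi_0:\ |b|\le|a|,\ a\ne0\}\;.
\]
Estimates are understood for $|\pi|=1$.

By \eqref{eq:spin}, the kernel $\cF_i$ of $d\vartheta_i$ is the horizontal lift of $\pi\otimes E^\C$. It is integrable, and $\vartheta_i$ vanishes on it. So $\vartheta_i$ descends to the local leaf space.

\medskip\noindent{\it Step 1: comparison of the leaf spaces.}
In both manifolds the radially parallel coframe is $du+O(|u|^2)$. In this coframe $R^H$ has the constant coefficients \eqref{eq:spin}. In radial gauge
\begin{equation}\label{eq:radial}
\Gamma_i=\int_0^1t\,\iota_uR^H_i(tu)\,dt\;,
\end{equation}
so $\Gamma_1-\Gamma_0=O(|u|^3)$. Let $X^i_e$ be the horizontal lift of the frame vector $\pi\otimes e$. These fields span $\cF_i$, and
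\[
X^1_e-X^0_e=O(|e|\,|u|^2)\;.
\]

Consider the slice $T:=\{(\bar\pi_0\otimes e,\pi)\}$ with $e\in E^\C$ small. It is transverse to $\cF_i$ along $\{0\}\times H_+$, since $\pi$ is not proportional to $\bar\pi_0$ there. By \eqref{eq:spin},
\[
R(\bar\pi_0\otimes e',\bar\pi_0\otimes e)(\bar\pi_0\otimes e)=0\;.
\]
So $t\,\bar\pi_0\otimes e'$ is a Jacobi field along the ray $t\,\bar\pi_0\otimes e$, and the coframe restricts to exactly $du$ on $\bar\pi_0\otimes E^\C$. Then \eqref{eq:radial} gives $\vartheta_1|_T=\vartheta_0|_T$.

Let $pr_i$ be the projection onto $T$ along the local leaves of $\cF_i$. It commutes with the scaling of $\pi$, and $pr_i^*(\vartheta_i|_T)=\vartheta_i$. It is the time-one flow of $X^i_e$ for a suitable $e=O(|u|)$. Therefore
\[
pr_1-pr_0=O(|u|^3)\;.
\]

For the ball, the evaluation map $e_0$ is given in our coordinates by
\[
F_0(u,a\pi_0+b\bar\pi_0)=\exp(X_u)\cdot\big((b/a,0),(a^2,0)\big)\;.
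\]
Here $X_u$ is the transvection belonging to $u$, acting projectively on $T^*\C^N$. So $F_0$ extends holomorphically to a neighbourhood of $\{0\}\times H_+$, and it satisfies $F_0^*(w\cdot dz)=i\vartheta_0$. It follows that $\ker dF_0=\cF_0$ and $F_0=F_0\circ pr_0$. Define $F_1:=F_0\circ pr_1$. This map is constant on the local leaves of $\cF_1$, has the same homogeneity in $\pi$ as $F_0$, and satisfies
\begin{equation}\label{eq:F}
F_1^*(w\cdot dz)=i\vartheta_1\;,\qquad F_1-F_0=O(|u|^3)\;.
\end{equation}

\medskip\noindent{\it Step 2: the hypersurface.}
For real $\pi\neq0$ let $\pi^\perp$ be the unit vector obtained by a quarter turn, with respect to some Euclidean metric on $H$. The real slice
\[
T_\R:=\{(\pi^\perp\otimes e,\pi):\ \pi\in H\setminus0,\ e\in E\text{ small}\}
\]
is transverse to the real leaves of both foliations. Let $\mathbf c=\{(\zeta,0):|\zeta|=1\}$. By \eqref{eq:stat} and \eqref{eq:equiv}, $F_0$ maps $T_\R/\pm1$ diffeomorphically onto the positive conormal bundle $\{(z,p\,\partial r_B):p>0\}$ of a neighbourhood of $\mathbf c$ in the sphere.

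By \eqref{eq:F}, the $z$-component of $F_1$ embeds $T_\R/\R^*$, for small $e$, as a real hypersurface $Y\supset\mathbf c$. Since $\vartheta_1$ is real on $T_\R$, the form $\re(w\cdot dz)$ vanishes on $F_1(T_\R)$. Hence $F_1(T_\R)$ is the positive conormal bundle of $Y$. Every real point $(u,\pi)$ with small $u$ lies on a real leaf of $\cF_1$ meeting $T_\R$. So $F_1$ maps all these points into that conormal bundle.

Write $Y=\{|z|^2=1+f(z/|z|)\}$, and let $d$ denote the distance to $\mathbf c$, which on $Y$ is comparable to $|e|$. By \eqref{eq:F}, both the points and the conormals of $Y$ differ by $O(d^3)$ from those of the sphere. Thus $df=O(d^3)$. Since $f$ vanishes on $\mathbf c$, we conclude that $f=O(d^4)$.

Choose a smooth cut-off function $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and put
\[
r_\epsilon:=|z|^2-1-\chi(d/\epsilon)\,f(z/|z|)\;.
\]
The derivatives of $r_\epsilon-r_B$ of order $k\le4$ are $O(\epsilon^{4-k})$. So for small $\epsilon$ the functions $r_\epsilon$ have a common size $A$, and $\|r_\epsilon-r_B\|_{C^{3,1/2}}=O(\sqrt\epsilon)$. By Theorem \ref{thm:complete} we can fix $\epsilon$ such that $D:=\{r_\epsilon<0\}$ is strongly convex and $M(D)$ is geodesically complete. Near $\mathbf c$ we have $\partial D=Y$.

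\medskip\noindent{\it Step 3: the isomorphism.}
For real $u$ near $0$ and $\pi$ near $\pi_0$ define
\[
(\vp(\zeta),\psi(\zeta)):=F_1(u,\pi+\zeta\bar\pi)\;.
\]
These maps are holomorphic near $\bar\Delta$, and $\vp$ is close to $(\zeta,0)$. For $|\zeta|=1$ the spinor $\pi+\zeta\bar\pi$ is $\zeta^{1/2}$ times a real spinor. By Step 2 and homogeneity, $(\vp,\psi)$ therefore satisfies \eqref{eq:stat} for $r_\epsilon$, and is a stationary pair of $D$.

We obtain a smooth, locally equivariant map from an open subset of $\mathcal U(M_1)$ to $\cC(D)$. By \eqref{eq:F} it preserves every $\Theta_\zeta$, and it preserves $\rho$ because $\Theta_\zeta(V_b)=\rho\,b(\zeta)$ on both sides. Thus it preserves the connection forms and their curvature. By \eqref{eq:R}, the three curvature forms are the fundamental two-forms of the base, multiplied by constants that depend only on $\nu$. These two-forms are non-degenerate and determine $g$ and $Q$. The induced map from a neighbourhood of $m_1$ to $M(D)$ is therefore a local isomorphism.
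\end{proof}

The para-HK/QK correspondence takes analytic data to analytic metrics. The temporal $c$-map is defined by a holomorphic prepotential, so its metrics are always analytic. This gives the following application.

\begin{corollary}
Every point of a deformed or undeformed temporal $c$-map space \cite{DV,CDMV} has a neighbourhood isometric to an open subset of a simply connected, geodesically complete para-quaternionic K\"ahler manifold. The same holds for Euclidean $c$-map spaces with real-analytic prepotential, and for every para-quaternionic K\"ahler metric obtained from real-analytic data by the para-HK/QK correspondence.
\end{corollary}

\begin{corollary}
In every dimension $4n$ there is an infinite-dimensional family of pairwise non-isomorphic, simply connected, geodesically complete para-quaternionic K\"ahler manifolds with finite automorphism group. There are also geodesically complete examples with full holonomy $Sp(2n,\R)\cdot Sp(2,\R)$ whose automorphism group is not transitive.
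\end{corollary}

\begin{proof}
Every $C^\infty$-neighbourhood of the ball contains an infinite-dimensional family of inequivalent domains without non-trivial holomorphic automorphisms \cite{BSW,GK}. Theorems \ref{thm:M} and \ref{thm:complete} then give the first statement.

For the second, apply Theorem \ref{thm:germ} to a germ of para-quaternionic projective space. The resulting $M(D)$ has full holonomy. If its automorphism group were transitive, then $\mathrm{Aut}(D)$ would be non-compact, and $D$ would be biholomorphic to the ball by Wong's theorem \cite{Wo}. But the holonomy of $M(B)$ is $U(n)\cdot SU(1,1)$.
\end{proof}

\begin{remark}
We have not decided whether $M(D)$ is complete for every strongly convex domain. Theorem \ref{thm:complete} reduces this to excluding trapped null geodesics. Analyticity in Theorem \ref{thm:germ} is used only to complexify the metric in the construction of $F_1$, and we do not treat germs that are merely smooth. Our manifolds are non-compact, and the construction does not address the existence of compact examples.
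\end{remark}

\end{document}
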